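# Logarithmic rigidity and Gaussian fluctuations for random lifts and random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the bulk eigenvalues of random $N$-lifts of a fixed weighted graph and of random regular graphs of fixed degree. Away from finitely many energies, we prove that the eigenvalue counting function stays within $O(\log N)$ of the prediction of the universal cover, with exponential tails. This gives a local law on the scale $N^{-1}\log N$. We also prove that the counting function is asymptotically Gaussian with variance $\pi^{-2}\log N$, as for the GOE. The proof treats each newly exposed group of edges as a finite rank deformation and iterates the master equation of spiked random matrix models.

*Keywords:* Random lifts, Random regular graphs, Eigenvalue rigidity, Finite rank deformation, Subordination

## 1. Introduction

Sparse random graphs are a demanding test of random matrix theory. Their adjacency matrices have a bounded number of nonzero entries in each row, yet their eigenvalues are expected to be as evenly spaced as those of the Gaussian orthogonal ensemble (GOE).

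The standard model with a prescribed local geometry is the random lift [1]. Take a finite graph with vertex set $\mathsf V$, directed edge set $\mathsf E$, weights $t_e$ and potentials $b_a$. Its random $N$-lift is described by

$$
H=\sum_{a\in\mathsf V}b_a\,\mathbf e_a\mathbf e_a^{\top}\otimes I_N+\sum_{e\in\mathsf E}t_e\,\mathbf e_{o(e)}\mathbf e_{o(\bar e)}^{\top}\otimes U_e. \tag{1.1}
$$

Here $o(e)$ is the origin of $e$ and $\bar e$ is its reversal. The $U_e$ are uniform permutation matrices, independent apart from the relation $U_{\bar e}=U_e^\top$. The spectral distribution of $H$ converges to the density of states of the universal cover. We ask down to which scale this approximation holds, and how the error fluctuates.

### 1.1. Some related results on sparse random graphs

For regular graphs of fixed degree $d$, the limit is the Kesten–McKay law [21]. Local laws were proved in [5] for large fixed $d$ and in [17] for all $d\ge3$. Huang, McKenzie and Yau [16] obtained eigenvalue rigidity throughout the spectrum up to a factor $N^\epsilon$. In the bulk, their bound on the counting function is $N^\epsilon$. Bulk universality was recently established in [22].

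Less is known for a general base graph. Bordenave and Collins [7] showed that the new eigenvalues of a random lift approach the spectrum of the universal cover; see [10] for another proof. Quantum ergodicity was proved in [2]. We are not aware of a local law for (1.1) near the scale of the eigenvalue spacing.

Sharper results are available for dense matrices. Bulk eigenvalues of the Gaussian ensembles have Gaussian fluctuations of order $N^{-1}\sqrt{\log N}$ [14, 23], and their maximal displacement has order $N^{-1}\log N$ [9]. For polynomials in Wigner matrices, bulk universality holds outside a finite set of energies when the polynomial is noncomposite [13].

### 1.2. An overview of our results

We prove two theorems, each valid for lifts and for uniform random regular graphs.

Theorem 3.1 bounds the error of the counting function by $C\log N$, uniformly on compact sets of regular energies. All but finitely many points of the limiting spectrum are regular. For regular graphs this replaces $N^\epsilon$ in [16] by $\log N$ in the bulk. Theorem 3.4 identifies the fluctuations of the counting function and of individual eigenvalues. To our knowledge, it is new for regular graphs of fixed degree as well.

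Our starting point is the treatment of spiked Haar models by Ding and Ji [11], which develops the approach of [19]. There a finite rank deformation is encoded by a small determinant $\det(\mathcal D^{-1}+x\mathbf U^*\mathbf G\mathbf U)$ and the Woodbury identity. The block $\mathbf U^*\mathbf G\mathbf U$ is then compared with a diagonal matrix built from subordination functions. In [11] this is done once, and a local law is the input. We do it $N$ times, starting from a graph with no edges, and the local law is the output.

Several other ingredients have precedents. Closing unexplored edges with the Green function of the tree is in the spirit of the tree extensions in [5, 17]. Characteristic polynomials and counting functions of invariant ensembles were decomposed into independent factors or martingale increments in [8, 18]. Following a random graph process by a differential equation is the method of [24]. The deterministic part of our determinant identity is a version of the formula in [4].

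Section 2 defines the models and Section 3 states the results. Section 4 derives the exact identities and explains the strategy. Sections 5 and 6 contain the proofs of the two theorems.

**Conventions.** We write $\|\cdot\|$ for the Euclidean or operator norm and $\operatorname{Im}A=(A-A^*)/2\mathrm i$. The constants $c,C>0$, and those in $O(\cdot)$, depend only on the weighted base graph (or on $d$) and on a fixed compact set of energies. We always take $N$ sufficiently large.

## 2. Definition of the models

### 2.1. Some notations and assumptions

Loops and multiple edges are allowed in the base graph, and every edge gives two directed edges $e\neq\bar e$. Put $m=|\mathsf E|$, and let $J$ be the $m\times m$ matrix $J_{ef}=\mathbf 1(f=\bar e)$.

**Assumption 2.1.** The base graph is finite and connected. All degrees are at least two and some degree is at least three. The $b_a$ are real, and $t_e=t_{\bar e}$ is real and nonzero.

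Write $e\to f$ if $o(f)=o(\bar e)$ and $f\ne\bar e$. Under Assumption 2.1 the non-backtracking matrix $(\mathbf 1(e\to f))$ is irreducible; see [20].

Consider the operator with the same weights on the universal cover. Let $g_a(z)$ be its diagonal Green function at a vertex above $a$. The density of states $\mu$ is the probability measure with Stieltjes transform $|\mathsf V|^{-1}\sum_ag_a$. Let $\sigma_e(z)$ be $t_e^2$ times the Green function at the root of the branch into which $e$ points. Schur's formula gives, for $z\in\mathbb C_+$,

$$
\frac{t_e^2}{\sigma_e}=b_{o(\bar e)}-z-\sum_{f:\,e\to f}\sigma_f,\qquad \frac1{g_a}=b_a-z-\sum_{f:\,o(f)=a}\sigma_f. \tag{2.1}
$$

The $\sigma_e$ play the part of the subordination functions. For $\phi:\mathbb C\to\mathbb C$, define the matrix

$$
\mathsf B^\phi_{ef}=\phi(\sigma_e/t_e)\,\mathbf 1(e\to f).
$$

**Definition 2.2.** An energy $E\in\mathbb R$ is *regular* if every $\sigma_e$ extends analytically to a neighborhood of $E$, every $s_e:=\operatorname{Im}\sigma_e(E)$ is positive, and $1$ is not an eigenvalue of $\mathsf B^{\phi}(E)$ for $\phi(\zeta)=\zeta^2$.

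Regular energies form an open set, on which $\mu$ has a continuous positive density $\varrho$. The imaginary part of (2.1) reads

$$
s=\mathsf B^{|\cdot|^2}s. \tag{2.2}
$$

**Lemma 2.3.** *All but finitely many points of $\operatorname{supp}\mu$ are regular.*

*Proof.* The functions $\sigma_e$ and $g_a$ are algebraic [3]. So is $\det(I-\mathsf B^{\zeta^2})$, which tends to $1$ as $z\to\mathrm i\infty$. Hence, outside a finite subset of $\mathbb R$, these functions extend analytically and are nonzero.

On each complementary interval, $s_e$ is algebraic, so it vanishes identically or has finitely many zeros. Remove the isolated zeros as well. By (2.2) and irreducibility, on each remaining interval either all $s_e$ are positive or all vanish. In the first case the interval is regular. In the second case the $g_a$ are real there, and the interval does not meet $\operatorname{supp}\mu$. ∎

### 2.2. The models

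**(L)** The matrix $H$ is the random lift (1.1), under Assumption 2.1.

**(R)** The matrix $H$ is the adjacency matrix of a uniform simple $d$-regular graph with $N$ edges, where $d\geq3$ is fixed. Here $\mu$ is the Kesten–McKay law. We call all energies $E=-2\sqrt{d-1}\cos\vartheta$ with $0<\vartheta<\pi$ regular, and set $\sigma=e^{\mathrm i\vartheta}/\sqrt{d-1}$.

In both cases let $\mathcal V$ be the vertex set, so that $|\mathcal V|$ is a fixed multiple of $N$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H$, and put

$$
\mathcal N(E)=\#\{i:\lambda_i\le E\},\qquad \mathcal N^\circ(E)=|\mathcal V|\,\mu((-\infty,E]).
$$

The typical location of $\lambda_i$ is $q_i=\inf\{E:\mathcal N^\circ(E)\ge i\}$.

## 3. Main results

Throughout, $\mathcal I$ is a compact interval of regular energies.

### 3.1. Eigenvalue rigidity

**Theorem 3.1 (Counting function).** *In either model there are $c,C>0$ such that, for all $x\ge C\log N$,*

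$$
\mathbb P\Big(\sup_{E\in\mathcal I}|\mathcal N(E)-\mathcal N^\circ(E)|\ge x\Big)\le e^{-cx}.
$$

Applying the theorem on a slightly larger interval, where $\varrho$ is bounded below, gives the following.

**Corollary 3.2 (Local law and rigidity).** *For every $A>0$ there is $C_A$ such that the following holds with probability at least $1-N^{-A}$. Every interval $\mathcal I'\subset\mathcal I$ contains $|\mathcal V|\mu(\mathcal I')$ eigenvalues, up to an error $C_A\log N$. Moreover,*

$$
|\lambda_i-q_i|\le \frac{C_A\log N}{N}\qquad\text{whenever } q_i\in\mathcal I.
$$

**Remark 3.3.** The order $\log N$ is that of the maximal deviation for the GOE [9]. For the present models, the only lower bound we prove is the order $\sqrt{\log N}$ given by the next theorem. Unlike [16], we do not treat the spectral edges.

### 3.2. Gaussian fluctuations

**Theorem 3.4 (Central limit theorem).** *In either model, for every deterministic sequence $E_N\in\mathcal I$,*

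$$
\frac{\pi\,\big(\mathcal N(E_N)-\mathcal N^\circ(E_N)\big)}{\sqrt{\log N}}
$$

*converges in distribution to a standard Gaussian. If $i=i_N$ satisfies $q_i\in\mathcal I$, the same holds for*

$$
\frac{\pi|\mathcal V|\varrho(q_i)\,(\lambda_i-q_i)}{\sqrt{\log N}}.
$$

**Remark 3.5.** The last condition in Definition 2.2 cannot be omitted here. For lifts of $K_{3,3}$ with unit weights and no potential, it is the only condition that fails at $E=0$. The spectrum is then symmetric, so $\mathcal N(0)\geq\mathcal N^\circ(0)$ always.

## 4. Preliminary results and proof strategy

### 4.1. The exposure process

We put the two models in a common form. There are $m$ classes of half-edges, indexed by $e\in\mathsf E$ and each of size $N$. A half-edge $x$ is attached to a vertex $o(x)\in\mathcal V$. The classes $e$ and $\bar e$ are matched by a uniform bijection, independently for different pairs. A matched pair $x,x'$ adds $t_e$ to the entries $(o(x),o(x'))$ and $(o(x'),o(x))$ of $H$.

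For (L), the class $e$ has one half-edge at each vertex above $o(e)$.

For (R), we use the configuration model, with $d$ half-edges at each vertex. We split the $2N$ half-edges uniformly into two classes $e,\bar e$ of size $N$ and condition on the split. We set $t_e=1$, $b=0$ and $\sigma_e=\sigma_{\bar e}=\sigma$. The resulting graph is simple with probability bounded below, and it is uniform given this event [6]. We impose simplicity only at the end of each proof.

Fix a regular energy $E$, and define

$$
\gamma_e=\frac{t_e}{t_e^2-\sigma_e\sigma_{\bar e}},\qquad g_e=\frac{\sigma_{\bar e}}{t_e^2-\sigma_e\sigma_{\bar e}},\qquad h_e=|\gamma_e|s_e .
$$

The denominator is nonzero because $\sigma_e,\sigma_{\bar e}\in\mathbb C_+$. Choose the same square root for $\gamma_e=\gamma_{\bar e}$. A half-edge inherits $\sigma,s,g,\gamma,h$ from its class, and we use the same letters for the corresponding diagonal matrices.

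By (2.1) in case (L), and by direct calculation in case (R), every half-edge $x$ satisfies

$$
\frac1{g_x}=b_{o(x)}-E-\sum_{x':\,o(x')=o(x)}\sigma_{x'}. \tag{4.1}
$$

Since $1/g_e=t_e^2/\sigma_{\bar e}-\sigma_e$, we also have

$$
\operatorname{Im}g_e-s_e|g_e|^2=|\gamma_e|^2s_{\bar e}>0. \tag{4.2}
$$

We expose the graph in rounds $n=N,N-1,\dots,1$. In *state $n$*, each class has $n$ unmatched, or *free*, half-edges. Round $n$ chooses a uniform free half-edge $u_e$ in each class, independently, and joins $u_e$ to $u_{\bar e}$.

Let $H_n$ consist of the potential and the edges present in state $n$. Put

$$
\Sigma_n=\sum_{x\text{ free}}\sigma_x\,\mathbf e_{o(x)}\mathbf e_{o(x)}^\top,\qquad A_n=H_n-E-\Sigma_n,\qquad G=A_n^{-1}.
$$

For fixed $N$ there are finitely many possible matrices $H_n$. Until Section 5.3 we assume that $E$ is not an eigenvalue of any of them. Then $A_n$ is invertible. Indeed, if $A_n\psi=0$, taking the imaginary part of $\psi^*A_n\psi$ shows that $\Sigma_n\psi=0$, so $H_n\psi=E\psi$.

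Our main object is the complex symmetric matrix $S$, indexed by the free half-edges, defined by

$$
\Gamma_{xy}:=G_{o(x)o(y)},\qquad \Gamma=g-\gamma^{1/2}S\gamma^{1/2}.
$$

By (4.1), the diagonal of $S$ vanishes in state $N$.

**Lemma 4.1 (Ward identity).** *In every state, $\|S\|\le C$. For each free $x$ in class $e$,*

$$
\sum_y|S_{xy}|^2h_y=h_{\bar e}+O(|S_{xx}|). \tag{4.3}
$$

*Proof.* The identity $\operatorname{Im}G=G(\operatorname{Im}\Sigma_n)G^*$ gives $\operatorname{Im}\Gamma=\Gamma s\Gamma^*$. Hence $\|s^{1/2}\Gamma s^{1/2}\|\le1$, which bounds $S$. The $(x,x)$ entry of the identity is

$$
|\gamma_e|\sum_y|S_{xy}|^2h_y=\operatorname{Im}g_e-s_e|g_e|^2+O(|S_{xx}|).
$$

Now use (4.2). ∎

### 4.2. The master equation

For round $n$, let $\Lambda=(S_{u_eu_f})_{e,f\in\mathsf E}$. A prime denotes a quantity in the state after the round.

**Lemma 4.2.** *The matrix $J-r\Lambda$ is invertible for $0\le r\le1$. With $\Psi=(J-\Lambda)^{-1}$, we have*

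$$
S'_{xy}=S_{xy}+\sum_{e,f}S_{xu_e}\Psi_{ef}S_{u_fy}. \tag{4.4}
$$

*Let $\ell_n=\operatorname{Im}\operatorname{Tr}\log(I-J\Lambda)$, with the principal logarithm, so that $|\ell_n|\le m\pi$. There is a continuous deterministic function $\Theta$, independent of $N$, such that*

$$
\mathcal N(E)=N\Theta(E)-\frac1\pi\sum_{n=1}^N\ell_n. \tag{4.5}
$$

*Proof.* Let $W$ have columns $\mathbf e_{o(u_e)}$, and put $\Xi=\operatorname{diag}(\sigma_e)+\operatorname{diag}(t_e)J$. Then

$$
A_{n-1}=A_n+W\Xi W^\top,\qquad \Xi^{-1}=\gamma J-g,\qquad \operatorname{Im}\Xi=s.
$$

Set $\Gamma_r=g-r\gamma^{1/2}\Lambda\gamma^{1/2}$, so that $\Gamma_1=W^\top GW$. We have

$$
\Xi^{-1}+\Gamma_r=\gamma^{1/2}(J-r\Lambda)\gamma^{1/2}. \tag{4.6}
$$

We claim that $k(\theta,r)=\det(I+\theta\Xi\Gamma_r)$ has no zero on $[0,1]^2$.

For $r=1$, it equals $\det(A_n+\theta W\Xi W^\top)/\det A_n$. This is nonzero at $\theta=1$. If $\theta<1$, a kernel vector vanishes at the origins of all half-edges free in state $n$, again by taking imaginary parts. It therefore lies in $\ker A_n=\{0\}$.

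For $r<1$, note that $\operatorname{Im}\Gamma_1\ge\Gamma_1s\Gamma_1^*$. By (4.2), $\Gamma_0$ satisfies this inequality strictly. By convexity, so does $\Gamma_r$. Thus $\Gamma_r$ is invertible and $\operatorname{Im}\Gamma_r^{-1}<-s$. It follows that $\operatorname{Im}(\Gamma_r^{-1}+\theta\Xi)<0$, proving the claim.

The invertibility of $J-r\Lambda$ now follows from (4.6). The Woodbury identity

$$
G'=G-GW(\Xi^{-1}+\Gamma_1)^{-1}W^\top G
$$

gives (4.4).

For an invertible matrix $A$ with $\operatorname{Im}A\le0$, let $\Phi(A)$ be $-1/\pi$ times the sum of the arguments of its eigenvalues, taken in $[-\pi,0]$. This function is continuous. Moreover, $\Phi(A_0)=\mathcal N(E)$. By (4.1), $\Phi(A_N)$ is $N$ times a continuous deterministic function of $E$.

The quantity $-\pi(\Phi(A_{n-1})-\Phi(A_n))$ is the increment of $\arg k$ along the side $r=1$ of the square. Since $k=1$ on the side $\theta=0$, this is the sum of the increments along $r=0$ and along $\theta=1$. The first is a continuous deterministic function of $E$. By (4.6), the second is the increment of $\arg\det(I-rJ\Lambda)$, which is $\ell_n$. Summing over $n$ proves (4.5). ∎

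### 4.3. The initial state

In state $n$ we follow the diagonal of $S$ through

$$
D=\sum_x|S_{xx}|^2,\qquad T_e=\sum_{x\in e}S_{xx}.
$$

We also follow the bounded symmetric $m\times m$ matrices

$$
Z^\phi_{ef}=\frac1n\sum_{x\in e,\,y\in f}\phi(S_{xy}).
$$

We call these $Y,M,P,F$ when $\phi(\zeta)$ is $\zeta,\ \zeta^2,\ |\zeta|^2,\ |\zeta|^4$, respectively. A subscript $n$ specifies the state.

Let $\Pi=Jhh^\top/(h^\top Jh)$, where $h=(h_e)$ is now a column vector. Then $\Pi^2=\Pi$ and $\operatorname{Tr}\Pi=1$. Averaging (4.3) over a class gives $Ph=Jh+O(\sqrt{D/n})$. Therefore

$$
PJ\,\Pi=\Pi+O(\sqrt{D/n}),\qquad \Pi\,PJ=\Pi+O(\sqrt{D/n}). \tag{4.7}
$$

**Lemma 4.3.** *Let $X$ be any of the three matrices*

$$
MJ,\qquad FJ,\qquad PJ-\Pi. \tag{4.8}
$$

*Then $\|(I-rX_N)^{-1}\|\le C$ for $0\le r\le1$, uniformly on compact sets of regular energies. In case (R) this holds outside an event of probability $e^{-cN}$ for the split.*

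*Proof.* In state $N$ the matrix $G$ is diagonal. Thus $S_{xy}=-g_x\gamma_x^{-1/2}\gamma_y^{-1/2}$ if $x\ne y$ have the same origin, and $S_{xy}=0$ otherwise.

*Case (L).* Since $g_{\bar e}/\gamma_e=\sigma_e/t_e$, the matrix $JZ_N^\phi$ is diagonally similar to $\mathsf B^\phi$ for each of the three functions involved. Hence $Z_N^\phi J$ has the spectrum of $\mathsf B^\phi$.

By (2.2), $p_{ef}=\mathsf B^{|\cdot|^2}_{ef}s_f/s_e$ is an irreducible stochastic matrix. So $P_NJ$ has spectral radius one, and $1$ is a simple eigenvalue. By (4.7) with $D=0$, its spectral projection is $\Pi$.

The entries of $\mathsf B^{\zeta^2}$ have the same moduli as those of $\mathsf B^{|\cdot|^2}$. Its spectral radius is therefore at most one, and $1$ is not an eigenvalue by Definition 2.2.

Finally, $\mathsf B^{|\cdot|^4}$ is similar to $(p_{ef}^2)$. This is irreducible and substochastic. Some row sum is less than one, because some degree is at least three. Its spectral radius is less than one.

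None of the matrices (4.8) thus has an eigenvalue in $[1,\infty)$. Compactness gives the bound.

*Case (R).* The nonzero entries of $S$ equal $-\sigma$. Hence

$$
P_N=\begin{pmatrix}1-p&p\\p&1-p\end{pmatrix},\qquad M_N=e^{2\mathrm i\vartheta}P_N,\qquad F_N=\frac{P_N}{d-1},
$$

where $p$ depends on the split. Its mean is $N/(2N-1)$, and exchanging two half-edges changes it by $O(1/N)$. By Azuma's inequality, $|2p-1|\le1/2$ outside an event of probability $e^{-cN}$. The eigenvalues of $P_NJ$ are $1$ and $2p-1$, and the claim follows. ∎

In case (R) we henceforth condition on a split satisfying Lemma 4.3.

### 4.4. Proof strategy

By (4.5), we must estimate $\sum_n\ell_n$. Since $S$ is bounded, a random off-diagonal entry has mean $O(1/n)$ and variance $O(1/n)$. If the diagonal of $S$ is small, $\ell_n$ has the same properties. The logarithm in both theorems then comes from $\sum_n1/n$.

For Haar randomness, concentration on the sphere would control the diagonal terms. For permutations we must show that the diagonal stays small as cycles form. By (4.4), the evolution of $T$ and $D$ is governed by $MJ$ and $FJ$. In the time variable $\log(N/n)$, these matrices approximately solve $\dot X=X^2-X$. Lemma 4.3 shows that they tend to zero, after which $T$ and $D$ are damped.

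The matrix $PJ-\Pi$ tends to zero in the same way. The variance in Theorem 3.4 is therefore determined by $\operatorname{Tr}\Pi=1$.

## 5. Proof of Theorem 3.1: eigenvalue rigidity

We write $\mathbb E_n$ for expectation conditional on the process up to state $n$.

### 5.1. Estimates for one round

**Lemma 5.1.** *Let $n\geq2$ and $1\le K\le n$. Suppose that $D\le K$ and $\|T\|\le K$ in state $n$. Put $\rho=\sqrt{K/n}$ and $\omega=\sqrt K+K\rho$.*

*(a) The increments of $T$ and $D$ are $O(1)$ and have conditional second moments $O(K/n)$. There is a number $0\le\mathcal A\le C_1\|F\|$, determined by the state, such that*

$$
\mathbb E_n(T'-T)=\frac{(MJ-I)T+O(\omega)}n,\qquad \mathbb E_n(D'-D)=\frac{(\mathcal A-1)D+O(\omega)}n.
$$

*(b) For each $X$ in (4.8), we have $\|X'-X\|\le C/n$ and*

$$
\mathbb E_n(X'-X)=\frac{X^2-X+O(\rho)}n.
$$

*(c) We have $|\mathbb E_n\ell_n|+\mathbb E_n\ell_n^2\le C(n^{-1}+K^2n^{-2})$.*

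*Proof.* **Step 1: expansion of $\Psi$.** Let $Q$ be a matrix on the free half-edges, determined by the state, with $\|Q\|\le C$. For $e\ne f$, the independence and uniformity of $u_e,u_f$ give

$$
|\mathbb E_nQ_{u_eu_f}|\le C/n,\qquad \mathbb E_n\big[|Q_{u_eu_f}|^2\,\big|\,u_e\big]\le C/n. \tag{5.1}
$$

Write $\delta_e=\Lambda_{ee}$, and let $\Lambda^o$ be the off-diagonal part of $\Lambda$. Put

$$
\delta=\max_e|\delta_e|,\qquad \alpha=\max_{e\ne f}|\Lambda_{ef}|,\qquad \beta=\max_e|\delta_e\delta_{\bar e}|,\qquad \varepsilon=\alpha+\beta.
$$

All these quantities are bounded, and

$$
\mathbb E_n\delta_e=T_e/n,\qquad \mathbb E_n\delta^2\le\rho^2,\qquad \mathbb E_n\alpha^2\le C/n,\qquad \mathbb E_n\beta^2\le K^2/n^2. \tag{5.2}
$$

Call the round *good* if $\varepsilon\le c_0$, for a small constant $c_0$. In a good round, the matrix $\Psi_0=(J-\operatorname{diag}(\delta_e))^{-1}$ has the blocks

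$$
\frac1{1-\delta_e\delta_{\bar e}}\begin{pmatrix}\delta_{\bar e}&1\\1&\delta_e\end{pmatrix}.
$$

In particular, $\Psi_0=J+O(\delta)$. We have $\Psi=\Psi_0+\Psi_0\Lambda^o\Psi_0+O(\alpha^2)$, and $J\Lambda^oJ$ has zero diagonal. Therefore

$$
\Psi_{ef}=J_{ef}+O(\varepsilon)\quad(e\ne f),\qquad \Psi_{ee}=\delta_{\bar e}+O\big(\varepsilon(\varepsilon+\delta)\big). \tag{5.3}
$$

In every round, (4.4) and Lemma 4.1 show that $S'-S$, on the half-edges that remain free, has rank at most $m$ and bounded norm. Its trace norm is therefore bounded. We use this in place of (5.3) when the round is not good.

**Step 2: the diagonal.** Let $\chi$ be a bounded function on the free half-edges, determined by the state. Put $Q=S\operatorname{diag}(\chi)S$ and $\alpha_Q=\max_{e\ne f}|Q_{u_eu_f}|$. By (4.4),

$$
L_\chi:=\sum_{x\text{ still free}}\chi_x(S'_{xx}-S_{xx})=\sum_{e,f}\Psi_{ef}Q_{u_eu_f}-\sum_f\chi_{u_f}(\Lambda\Psi\Lambda)_{ff}.
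$$

In a good round, (5.3) gives $(\Lambda\Psi\Lambda)_{ff}=O(\varepsilon(\varepsilon+\delta))$. Thus

$$
L_\chi=\sum_e\delta_{\bar e}Q_{u_eu_e}+\sum_eQ_{u_eu_{\bar e}}+O\big(\varepsilon(\varepsilon+\delta+\alpha_Q)\big).
$$

This also holds in the other rounds, where $\varepsilon>c_0$ and all terms are bounded. By (5.1), (5.2) and the Cauchy–Schwarz inequality,

$$
\mathbb E_nL_\chi=\sum_e\frac{T_{\bar e}}n\cdot\frac1n\sum_{u\in e}Q_{uu}+O(\omega/n),\qquad \mathbb E_n|L_\chi|^2\le C\rho^2. \tag{5.4}
$$

If $\chi$ is the indicator of class $f$, then $T_f'-T_f=L_\chi-\delta_f$ and $n^{-1}\sum_{u\in e}Q_{uu}=M_{fe}$. This proves (a) for $T$.

For $D$, take $\chi_x=\overline{S_{xx}}$. Then

$$
D'-D=-\sum_e|\delta_e|^2+2\operatorname{Re}L_\chi+\sum_{x\text{ still free}}|S'_{xx}-S_{xx}|^2.
$$

The first term has mean $-D/n$. We have $n^{-1}\sum_u|Q_{uu}|\le Cn^{-1}\sum_x|S_{xx}|\le C\rho$, so (5.4) gives $\mathbb E_nL_\chi=O(\omega/n)$.

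Let $a^e$ be the column of $S$ indexed by $u_e$, and set

$$
\nu=\sum_{e\ne f}\sum_x|a^e_x|^2|a^f_x|^2.
$$

Then $\nu\le C$, and independence gives $\mathbb E_n\nu\le C/n$. In every round,

$$
0\le\sum_{x\text{ still free}}|S'_{xx}-S_{xx}|^2\le C\Big(\sum_e|\delta_{\bar e}|^2\sum_x|a^e_x|^4+\varepsilon^2+\nu\Big).
$$

The right side is bounded, and its mean is at most $C_1\|F\|D/n+C\omega/n$. This proves (a) for $D$.

**Step 3: the matrices $M,P,F$.** Let $\phi$ be $\zeta^2$, $|\zeta|^2$ or $|\zeta|^4$. Suppose that $R,\widetilde R$ have bounded norms and $\operatorname{rank}(R-\widetilde R)\le m$. For any index set of product form,

$$
\Big|\sum_{x,y}\big(\phi(R_{xy})-\phi(\widetilde R_{xy})\big)\Big|\le C\|R-\widetilde R\|. \tag{5.5}
$$

For the quadratic functions, use the duality of the operator and trace norms. For the quartic one, bound each summand by $C(|R_{xy}|^2+|\widetilde R_{xy}|^2)|R_{xy}-\widetilde R_{xy}|$. The matrix in parentheses has bounded row and column sums, hence bounded norm. Applying this to each of the at most $m$ terms in the singular value decomposition of $R-\widetilde R$ proves (5.5).

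In particular, with $Z=Z^\phi$, we have $(n-1)Z'-nZ=O(1)$.

Put $B=\sum_ea^e(a^{\bar e})^\top$. On the remaining half-edges, $S'-S-B$ has rank at most $m$. Its norm is $O(\varepsilon+\delta)$ in every round. The rows and columns of $B$ indexed by the $u_e$ also have norm $O(\varepsilon+\delta)$. By (5.5),

$$
(n-1)Z'_{fg}=\sum_{x\in f,y\in g}\phi(S_{xy}+B_{xy})-\sum_{y\in g}\phi(S_{u_fy})-\sum_{x\in f}\phi(S_{xu_g})+O(\varepsilon+\delta).
$$

Each subtracted sum has mean $Z_{fg}$, and the error has mean $O(\rho)$.

Expand the first sum. The terms involving only $S$ give $nZ_{fg}$. The terms involving only one summand of $B$ are $\phi(a^e_x)\phi(a_y^{\bar e})$. By independence, their total mean is $(ZJZ)_{fg}$. We check that all mixed terms have mean $O(n^{-1/2})$.

- Terms linear in $B$ sum to entries $(SRS)_{u_eu_{\bar e}}$ or their conjugates. Here $R$ is a block of $(S_{xy})$, $(\overline{S_{xy}})$ or $(|S_{xy}|^2\overline{S_{xy}})$. These matrices have bounded norm, so (5.1) applies.
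- For quadratic $\phi$, a product of two different summands of $B$ contains a factor $\sum_{x\in f}a^e_xa^{e'}_x$ or $\sum_{x\in f}a^e_x\overline{a^{e'}_x}$ with $e\ne e'$. This is again covered by (5.1), and the other factor is bounded.
- For quartic $\phi$, we have $\mathbb E_n|B_{xy}|^2\le C/n^2$. Hence $\mathbb E_n\sum|S_{xy}|^2|B_{xy}|^2\le C/n$, and Cauchy–Schwarz gives $\mathbb E_n\sum|S_{xy}||B_{xy}|^3\le Cn^{-1/2}$. The mixed terms in $\sum|B_{xy}|^4$ are bounded by $C\sum_{e\ne e'}\sum_x|a^e_x|^3|a^{e'}_x|\le C\sqrt\nu$.

It follows that $\mathbb E_n(Z'-Z)=(ZJZ-Z+O(\rho))/n$. Multiplying by $J$ proves (b) for $MJ$ and $FJ$. For $X=PJ-\Pi$, use (4.7), which gives $X^2-X=(PJ)^2-PJ+O(\rho)$.

**Step 4: the determinant.** In a good round,

$$
\det(I-J\Lambda)=\det(I-\Psi_0\Lambda^o)\prod_{\{e,\bar e\}}(1-\delta_e\delta_{\bar e}).
$$

The same formula holds for $r\Lambda$, $0\le r\le1$. We may therefore take logarithms continuously in $r$ and obtain

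$$
\ell_n=-\operatorname{Im}\Big[\operatorname{Tr}J\Lambda^o+\tfrac12\operatorname{Tr}(J\Lambda^o)^2+\sum_{\{e,\bar e\}}\delta_e\delta_{\bar e}\Big]+O\big(\beta^2+\alpha\beta+\alpha^2(\alpha+\delta)\big). \tag{5.6}
$$

This holds in all other rounds too, since then $\beta^2+\alpha^3\ge c$. Finally, $|\mathbb E_n\delta_e\delta_{\bar e}|=|T_eT_{\bar e}|/n^2\le K^2/n^2$. Together with (5.1) and (5.2), this proves (c). ∎

### 5.2. Stability of the process

Divide the rounds into *windows* $N_{j+1}<n\le N_j$, where $N_j=\lceil2^{-j}N\rceil$.

**Lemma 5.2.** *Suppose that $\mathcal Y_N=0$ and, for $k<n\le N$,*

$$
\mathcal Y_{n-1}=\mathcal Y_n+n^{-1}(\mathcal A_n-I)\mathcal Y_n+\xi_n
$$

*in a normed space, where $k\geq1$. Assume that $\|\mathcal A_n\|\le L$ always and that $\|\mathcal A_n\|\le1/2$ for $n\le\theta N$. If every partial sum of the $\xi_n$, starting from the beginning of a window and staying within it, has norm at most $R$, then $\|\mathcal Y_k\|\le C(L,\theta)R$.*

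*Proof.* Within a window, subtract the running sum of the $\xi_n$ from $\mathcal Y_n$. The resulting sequence satisfies

$$
\|\widetilde{\mathcal Y}_{n-1}\|\le\Big(1+\frac{\|\mathcal A_n\|-1}n\Big)\|\widetilde{\mathcal Y}_n\|+\frac{(L+1)R}n.
$$

The sum of $1/n$ over a full window lies in $[1/3,1]$. Thus a window, full or not, takes a bound $y$ to at most $e^L(y+(L+2)R)$. A full window below $\theta N$ takes it to at most $e^{-1/6}y+(L+2)R$. The first estimate is needed only for a bounded number of initial windows and for the last one. ∎

For each $X$ in (4.8), define

$$
X_n^\circ=\frac nN\,X_N\Big(I-\big(1-\tfrac nN\big)X_N\Big)^{-1}.
$$

By Lemma 4.3 and Taylor's formula,

$$
\|X_n^\circ\|\le\frac{Cn}N,\qquad X^\circ_{n-1}-X_n^\circ=\frac{(X_n^\circ)^2-X_n^\circ}n+O(N^{-2}). \tag{5.7}
$$

Given $K$ and constants $C_2,C_3$, call state $n$ *admissible* if

$$
D_n\le K,\qquad \|T_n\|\le K,\qquad \|X_n-X_n^\circ\|\le C_2\sqrt{K/n}\quad\text{for all }X\text{ in (4.8)}. \tag{5.8}
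$$

Put $n_*=\lceil C_3K\rceil$. Let $\tau$ be the first inadmissible state among $N,N-1,\dots,n_*$, or $n_*$ if there is none. Then $\tau$ is a stopping time.

**Proposition 5.3.** *There are constants $C_2,C_3,K_0$ such that, for $K\ge K_0$ and $n_*\le N$, all states $n\ge n_*$ are admissible with probability at least $1-Ce^{-cK}\log N$.*

*Proof.* Let $c_1=\min\{1/8,1/(8C_1)\}$. Choose $\theta$ so that $\|X_n^\circ\|\le c_1$ for $n\le\theta N$. We will take $C_3$ large enough that $C_2C_3^{-1/2}\le c_1$.

For $n>\tau$, Lemma 5.1 and (5.7) put each of $T$, $D$ and $X-X^\circ$ in the form of Lemma 5.2. The respective operators are

$$
M_nJ,\qquad \mathcal A,\qquad \mathcal Y\mapsto X_n\mathcal Y+\mathcal YX_n^\circ.
$$

They are uniformly bounded. By admissibility, they have norm at most $1/2$ when $n\le\theta N$. The constant in Lemma 5.2 thus does not depend on $C_2$, $C_3$ or $K$. In each case, $\xi_n$ is a martingale difference plus the error in Lemma 5.1 and, where relevant, that in (5.7).

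We use Freedman's inequality [12] coordinatewise. If a real martingale has increments bounded by $b$ and predictable variance at most $v$, its maximal deviation exceeds $x$ with probability at most $2\exp(-x^2/(2v+2bx))$.

For $X-X^\circ$, the increments in window $j$ are $O(1/N_j)$. The martingale therefore stays below $C\sqrt{K/N_j}$, except with probability $Ce^{-cK}$. The accumulated error has the same bound. Lemma 5.2 gives $\|X_\tau-X^\circ_\tau\|\le C_2\sqrt{K/\tau}$ for a suitable $C_2$.

For $T$ and $D$, the increments are bounded and the variance in a window is $O(K)$. For any fixed $c_2>0$, the martingale stays below $c_2K$, except with probability $Ce^{-cK}$. The accumulated error is at most $C(\sqrt K+KC_3^{-1/2})$. Choose $c_2$ small, and then $C_3$ and $K_0$ large. Lemma 5.2 gives $D_\tau\le K$ and $\|T_\tau\|\le K$.

There are $O(\log N)$ windows. Outside the union of the exceptional events, state $\tau$ is admissible, which proves the proposition. ∎

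### 5.3. Completion of the proof

Take $K\ge\log N$. By Lemma 5.1(c), both the total absolute conditional mean and the predictable variance of $\sum_{n>\tau}\ell_n$ are at most

$$
C\sum_{n_*<n\le N}\big(n^{-1}+K^2n^{-2}\big)\le CK.
$$

The last $n_*$ rounds contribute at most $m\pi n_*$. By (4.5), Proposition 5.3 and Freedman's inequality,

$$
\mathbb P\big(|\mathcal N(E)-N\Theta(E)|>CK\big)\le Ce^{-cK}\log N. \tag{5.9}
$$

If $n_*>N$, this bound is trivial. The excluded splits in case (R) are absorbed into its right side.

The constants are uniform on a neighborhood of $\mathcal I$. This lets us remove the restriction on $E$ from Section 4.1. Replace $E$ by an allowed $E'>E$ so close to $E$ that $N|\Theta(E')-\Theta(E)|\le1$ and $\mathcal N(E')=\mathcal N(E)$ for every realization.

The graphs converge locally to their universal covers, so their spectral distributions converge weakly to $\mu$ in probability; see [7, 21]. Since $\mu$ has no atom at a regular energy, comparison with (5.9) shows that

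$$
N\Theta(E)=\mathcal N^\circ(E). \tag{5.10}
$$

Apply (5.9) on a grid of mesh $1/N$ in $\mathcal I$. Between consecutive grid points, $\mathcal N$ is monotone and $\mathcal N^\circ$ changes by $O(1)$. A union bound proves Theorem 3.1, with the factor $N\log N$ absorbed because $x\ge C\log N$. In case (R), conditioning on simplicity multiplies the probability by at most a constant. ∎

## 6. Proof of Theorem 3.4: Gaussian fluctuations

As in Section 5.3, we may assume that $E=E_N$ is an allowed energy. Take

$$
K=(\log N)^{1/4},\qquad n_1=\lfloor N/\log^4N\rfloor,\qquad n_2=\lceil\log^{10}N\rceil.
$$

By Proposition 5.3, all states $n\ge n_*$ are admissible with probability $1-o(1)$. All conditional estimates below are for $n>\tau$, and all martingales are stopped at $\tau$.

By Lemma 5.1(c), the rounds with $n>n_1$ or $n_*<n\le n_2$ have total absolute conditional mean and predictable variance $O(\log\log N+K)$. The last $n_*$ rounds contribute $O(K)$. All these contributions are $o(\sqrt{\log N})$ in probability. It remains to study the *middle rounds* $n_2<n\le n_1$.

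### 6.1. Conditional mean and variance

In the middle rounds, (5.7) and (5.8) give

$$
\|M\|+\|F\|+\|PJ-\Pi\|\le C\log^{-4}N. \tag{6.1}
$$

We also have $\mathbb E_n\alpha^4\le C\|F\|/n$. Hence the probability that a given round is not good is at most $C(\|F\|/n+K^2/n^2)$. Summing over $n$ shows that all middle rounds are good with probability $1-o(1)$.

We now take expectations in (5.6). Its first term has mean $\mathbb E_n\operatorname{Tr}J\Lambda^o=\operatorname{Tr}(YJ)/n$. In

$$
\operatorname{Tr}(J\Lambda^o)^2=\sum_{e,f}\Lambda^o_{\bar ef}\Lambda^o_{\bar fe},
$$

the terms with $f=e$ have mean $M_{e\bar e}/n$. The other nonzero terms involve four independent half-edges and have mean $O(n^{-2})$. The remaining terms of (5.6) have mean at most

$$
C\Big(\frac{K^2}{n^2}+\frac K{n^{3/2}}+\frac{\sqrt{K\|F\|}}n\Big)
$$

in absolute value. By (6.1),

$$
\mathbb E_n\ell_n=-\frac1n\operatorname{Im}\operatorname{Tr}(Y_nJ)+O\Big(\frac1{n\log N}\Big). \tag{6.2}
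$$

For the variance, (5.6) gives

$$
\ell_n=-2\sum_{\{e,\bar e\}}\operatorname{Im}\Lambda_{e\bar e}+O(\beta+\alpha^2).
$$

The error has second moment $o(1/n)$. The summands are conditionally independent, with means $O(1/n)$, and

$$
\mathbb E_n(\operatorname{Im}\Lambda_{e\bar e})^2=\frac{P_{e\bar e}-\operatorname{Re}M_{e\bar e}}{2n}.
$$

Consequently,

$$
\operatorname{Var}_n(\ell_n)=\frac{\operatorname{Tr}PJ-\operatorname{Re}\operatorname{Tr}MJ+o(1)}n=\frac{1+o(1)}n. \tag{6.3}
$$

The total predictable variance of the middle rounds is therefore $(1+o(1))\log N$, with probability tending to one. The increments are bounded. The martingale central limit theorem [15, Corollary 3.1] shows that

$$
\frac1{\sqrt{\log N}}\sum_{n_2<n\le n_1}(\ell_n-\mathbb E_n\ell_n) \tag{6.4}
$$

converges to a standard Gaussian.

### 6.2. The contribution of the constant vectors

The first term in (6.2) comes from vectors that are constant on each class. Bounding it term by term would give only $O(\log N)$, so we use a cancellation.

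**Lemma 6.1.** *With probability $1-o(1)$,*

$$
\sum_{n_2<n\le n_1}\frac1n\operatorname{Im}\operatorname{Tr}(Y_nJ)=O(\log\log N).
$$

*Proof.* Let $y^f_u=\sum_{x\in f}S_{ux}$. Then $\sum_u|y^f_u|^2\le Cn$. Summing (4.4) gives

$$
(n-1)Y'_{fg}-nY_{fg}=-y^g_{u_f}-y^f_{u_g}+\Lambda_{fg}+\sum_{e,e'}(y^f_{u_e}-\Lambda_{fe})\Psi_{ee'}(y^g_{u_{e'}}-\Lambda_{ge'}).
$$

Write the right side as $V_{fg}+R_{fg}$, where

$$
V_{fg}=-y^g_{u_f}-y^f_{u_g}+\sum_ey^f_{u_e}y^g_{u_{\bar e}}.
$$

By independence, $\mathbb E_nV=YJY-2Y$ and $\mathbb E_n\|V\|^2\le C$.

Put $w_e=\max_f|y^f_{u_e}|$, so that $\mathbb E_nw_e^2\le C$. In a good round, (5.3) gives

$$
\|R\|\le C(\alpha+\delta)\Big(1+\sum_ew_e\Big)+C\sum_ew_e^2(\varepsilon+|\delta_{\bar e}|).
$$

Conditionally on $u_e$, the mean of $\varepsilon+|\delta_{\bar e}|$ is $O(\rho)$. This follows from (5.1), (5.2) and the fact that each product $\delta_f\delta_{\bar f}$ has a factor independent of $u_e$. Hence $\mathbb E_n[\|R\|\mathbf 1(\text{good})]\le C\rho$.

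Set $X_n=Y_nJ$, a uniformly bounded sequence. In good rounds,

$$
X_{n-1}=X_n+\frac{X_n^2-X_n}n+\xi_n,\qquad \xi_n=\frac{\big(V-\mathbb E_nV+R\,\mathbf 1(\text{good})\big)J}{n-1}+O(n^{-2}).
$$

Use the last formula to define $\xi_n$ in every round before $\tau$.

Fix a small $\kappa\le1/10$. Divide the middle rounds into $O(\log\log N)$ consecutive blocks $b<n\le a$, with $b=\max\{\lceil a^{1-\kappa}\rceil,n_2\}$. By Doob's inequality, the largest partial sum of the $\xi_n$ in such a block has expected norm at most $C\sqrt{K/b}\le Ca^{-1/3}$. It is thus at most $a^{-1/4}$ in every block, except with probability

$$
O(n_2^{-1/12}\log\log N)=o(1).
$$

Assume this bound, and assume that all middle rounds are good. In a given block, define

$$
\widetilde X_a=X_a,\qquad \widetilde X_{n-1}=\widetilde X_n+\frac{\widetilde X_n^2-\widetilde X_n}n.
$$

As long as $\|X_n-\widetilde X_n\|\le1$, Gronwall's inequality bounds this difference by $a^{-1/4}(a/n)^C$. For $\kappa$ small enough, it therefore stays below $a^{-1/8}$ throughout the block. Replacing $X_n$ by $\widetilde X_n$ changes the sum over the block by $O(1)$.

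Each $\widetilde X_n$ is a polynomial in $X_a$. Its eigenvalues $\zeta_n$ are bounded and obey the scalar recursion, so

$$
\operatorname{Im}\zeta_{n-1}=\Big(1+\frac{2\operatorname{Re}\zeta_n-1}n\Big)\operatorname{Im}\zeta_n,\qquad 1-\zeta_{n-1}=(1-\zeta_n)\Big(1+\frac{\zeta_n}n\Big).
$$

A real eigenvalue stays real and contributes nothing. For a nonreal eigenvalue, $1-\zeta_n$ stays in one open half-plane. Its argument changes by $\operatorname{Im}\zeta_n/n+O(n^{-2})$ at each step, and by at most $\pi$ in total. Thus each block contributes $O(1)$, which proves the lemma. ∎

### 6.3. Completion of the proof

Combining (4.5), (5.10), (6.2), (6.4) and Lemma 6.1 proves the first assertion of Theorem 3.4 for lifts and for the configuration model.

For (R), let $\mathcal S$ be the event that the final graph is simple. Let $\mathcal S_1\supset\mathcal S$ be the event that the graph in state $n_1$ is simple. The expected number of edges that are loops or have a parallel edge is $O(1)$. Given the graph, the order of exposure is uniform. Hence $\mathbb P(\mathcal S_1\setminus\mathcal S)=O(n_1/N)=o(1)$.

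The event $\mathcal S_1$ has probability bounded below and is determined before the middle rounds. Conditioning on it preserves the martingale property in (6.4) and all estimates in probability. The limit therefore holds conditionally on $\mathcal S_1$, and hence on $\mathcal S$.

Finally, fix $x\in\mathbb R$ and put

$$
E_N=q_i+\frac{x\sqrt{\log N}}{\pi|\mathcal V|\varrho(q_i)}.
$$

Then $\mathcal N^\circ(E_N)=i+(x+o(1))\sqrt{\log N}/\pi$, and $\{\lambda_i\le E_N\}=\{\mathcal N(E_N)\ge i\}$. The second assertion follows from the first, applied on a slightly larger interval. ∎

## References

[1] A. Amit, N. Linial, Random graph coverings I: General theory and graph connectivity, *Combinatorica* 22 (2002).

[2] N. Anantharaman, M. Sabri, Quantum ergodicity on graphs: From spectral to spatial delocalization, *Ann. of Math.* 189 (2019).

[3] N. Avni, J. Breuer, B. Simon, Periodic Jacobi matrices on trees, *Adv. Math.* 370 (2020).

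[4] J. Banks, J. Breuer, J. Garza-Vargas, E. Seelig, B. Simon, A useful formula for periodic Jacobi matrices on trees, *Proc. Natl. Acad. Sci. USA* 121 (2024).

[5] R. Bauerschmidt, J. Huang, H.-T. Yau, Local Kesten–McKay law for random regular graphs, *Comm. Math. Phys.* 369 (2019).

[6] B. Bollobás, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, *European J. Combin.* 1 (1980).

[7] C. Bordenave, B. Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, *Ann. of Math.* 190 (2019).

[8] P. Bourgade, C. Hughes, A. Nikeghbali, M. Yor, The characteristic polynomial of a random unitary matrix: A probabilistic approach, *Duke Math. J.* 145 (2008).

[9] P. Bourgade, P. Lopatto, O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, *Geom. Funct. Anal.* 35 (2025).

[10] C.-F. Chen, J. Garza-Vargas, J. Tropp, R. van Handel, A new approach to strong convergence, arXiv:2405.16026.

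[11] X. Ding, H. C. Ji, Spiked multiplicative random matrices and principal components, *Stochastic Process. Appl.* 163 (2023).

[12] D. Freedman, On tail probabilities for martingales, *Ann. Probab.* 3 (1975).

[13] A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

[14] J. Gustavsson, Gaussian fluctuations of eigenvalues in the GUE, *Ann. Inst. H. Poincaré Probab. Statist.* 41 (2005).

[15] P. Hall, C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.

[16] J. Huang, T. McKenzie, H.-T. Yau, Optimal eigenvalue rigidity of random regular graphs, arXiv:2405.12161.

[17] J. Huang, H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, *Comm. Pure Appl. Math.* 77 (2024).

[18] R. Killip, Gaussian fluctuations for $\beta$ ensembles, *Int. Math. Res. Not.* (2008).

[19] A. Knowles, J. Yin, The isotropic semicircle law and deformation of Wigner matrices, *Comm. Pure Appl. Math.* 66 (2013).

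[20] M. Kotani, T. Sunada, Zeta functions of finite graphs, *J. Math. Sci. Univ. Tokyo* 7 (2000).

[21] B. McKay, The expected eigenvalue distribution of a large regular graph, *Linear Algebra Appl.* 40 (1981).

[22] OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint (2026), github.com/openai/math.

[23] S. O'Rourke, Gaussian fluctuations of eigenvalues in Wigner random matrices, *J. Stat. Phys.* 138 (2010).

[24] N. Wormald, Differential equations for random processes and random graphs, *Ann. Appl. Probab.* 5 (1995).
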